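\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\db}{\bar\partial}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

\centerline{\Large\bf LIOUVILLE STRUCTURES}
\bigskip
\centerline{\Large\bf ON ALMOST COMPLEX MANIFOLDS}
\vskip 1.2cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small We prove that every compact connected almost complex manifold of dimension at least six with non-empty boundary is a Liouville domain. The same holds for cobordisms, with any prescribed contact structure on the concave end. There is no restriction on the indices of the handles, on the fundamental group or on the number of boundary components; for instance, $S^5\times[0,1]$ is a Liouville domain. The proof uses approximately holomorphic hypersurfaces of foliated manifolds, whose topology is corrected by surgery on vanishing cycles.}
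\vskip 1cm

\section{Introduction.}

Y. Eliashberg proved in \cite{El} that an almost complex manifold of dimension $2m>4$, built with handles of index at most $m$, carries a Stein structure. In particular it has an exact symplectic form with convex boundary. It has been asked since \cite{EG} how much of this restriction on the topology is forced by convexity alone. D. McDuff \cite{Mc} found an exact convex $4$-manifold with disconnected boundary. Further examples $M\times[0,1]$, with $M$ aspherical and locally homogeneous, were given in \cite{Ge,Mi} and, in all dimensions, in \cite{MNW}. The closest general result is the $h$-principle of Eliashberg and Murphy \cite{EM}. It allows handles of high index, but it needs a concave overtwisted end, and such an end can never be filled. In this paper we remove the overtwisted end.

\begin{definition}
An almost complex cobordism is a compact manifold $W$ with $\partial W=\partial_-W\sqcup\partial_+W$, together with
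\begin{enumerate}
\item a cooriented contact structure $\xi$ on $\partial_-W$ (which may be empty),
\item an almost complex structure $J$ on $W$, compatible near $\partial_-W$ with the positive half of the symplectization of $\xi$.
\end{enumerate}
It is realized by a $1$-form $\lambda$ if $d\lambda$ is symplectic, the vector field $\zeta$ defined by $i_\zeta d\lambda=\lambda$ points inwards along $\partial_-W$ and outwards along $\partial_+W$, $\lambda$ defines $\xi$ on $\partial_-W$, and $J$ is homotopic relative to $\partial_-W$ to a structure compatible with $d\lambda$.
\end{definition}

We then call $(W,\lambda)$ a Liouville cobordism, and a Liouville domain if $\partial_-W=\emptyset$. Our main result is

\begin{theorem}\label{main}
Every connected almost complex cobordism $W$ of dimension $2n+2\ge 6$ with $\partial_+W\neq\emptyset$ is realized by a Liouville form.
\end{theorem}

\begin{corollary}\label{cor}
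\mbox{}
\begin{enumerate}
\item A compact connected manifold of dimension at least six with non-empty boundary is a Liouville domain if and only if it is almost complex.
\item $M\times[0,1]$ is a Liouville domain for every closed almost contact manifold $M$ of dimension at least five.
\item Every connected open almost complex manifold of dimension at least six has, in the given homotopy class, a complete Liouville form for which it is exhausted by Liouville domains.
\end{enumerate}
\end{corollary}

The hypotheses are sharp. By Stokes' theorem $\partial_+W$ cannot be empty. The theorem fails in dimension four, because the only tight contact structure on $S^3$ is not a component of a disconnected convex boundary \cite{Mc}. The same property of the standard spheres of higher dimension shows that the contact structure on $\partial_+W$ cannot be prescribed.

Our starting point is an observation of F. Presas \cite{Pr}. In odd dimension the approximately holomorphic hypersurfaces of \cite{Do,IMP} need not be isotopic to each other: the members of a contact pencil differ by surgeries of middle index. He asked how to control the topology of these hypersurfaces, and whether their hyperplane theorem can be proved by Lefschetz's own method. We carry out this program for foliated manifolds, where the same surgeries appear \cite{MT}. Every small piece of a Donaldson hypersurface turns out to lie in a Milnor fibre. This gives so many Lagrangian vanishing cycles that all the homology created by Donaldson's construction can be removed by surgery. Thickening the resulting foliated manifolds, we obtain Liouville handles of every index less than the dimension.

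Section \ref{prelim} collects the results that we quote and states the existence theorem for foliations that we need, Theorem \ref{block}. In Section \ref{proof} we deduce Theorem \ref{main} from it. Sections \ref{trans} and \ref{local} contain the approximately holomorphic geometry. Section \ref{ambient} constructs a foliated manifold of large dimension to which it is applied, and Section \ref{topology} performs the surgeries. Section \ref{open} treats open manifolds and non-exact forms.

\section{Definitions and results.}\label{prelim}

\subsection{Basic concepts.}
We write $I=[-1,1]$. A smooth cobordism is \emph{realizable} if every pair $(\xi,J)$ on it is realized by a Liouville form. A composition of realizable cobordisms is realizable. We use the following results.

\medskip\noindent{\bf (A)} \cite{El}, \cite[Chapter 13]{CE}. A cobordism of dimension $2m\ge6$ with handles of index at most $m$ is realizable. Every Weinstein domain can be deformed to a Stein domain.

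\medskip\noindent{\bf (B)} \cite{BEM}. An almost contact structure which is contact near a closed set is homotopic, relative to that set, to a contact structure. On a closed manifold every homotopy class contains an overtwisted structure.

\medskip\noindent{\bf (C)} \cite{EM}. A connected almost complex cobordism of dimension at least six between non-empty contact manifolds, with an overtwisted negative component, has a Liouville form inducing the given structures on both ends. This is proved for sutured cobordisms too, so it can be applied one handle at a time, as in the proof of \cite[Theorem A]{BM}. There is then a function $g$, locally constant near the boundary, such that $\zeta\cdot g\ge0$, with strict inequality outside a collar of the boundary and finitely many disjoint balls.

\medskip\noindent{\bf (D)} \cite{HH}, see also \cite{BHH}. A closed cooriented hypersurface in a contact manifold is isotopic to a convex one, $\Sigma=R_+\cup_\Gamma R_-$, with $R_\pm$ Weinstein. A compact connected contact manifold $K$ with such a boundary has a partial open book. That is, there are a Weinstein cobordism $\mathcal C$ with negative end $\Gamma$ and a connected Weinstein domain $P$, such that $K$ is obtained from a collar of $\Sigma$ by attaching the contactization $\mathcal C\times I$ along $\Gamma\times I$, and filling the new boundary with the contact handlebody $P\times I$.

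\medskip\noindent{\bf (E)} \cite{GS}, \cite{Br}. Thompson's group $\mathsf T$ has a classifying space with finite skeleta, and its standard minimal action on the circle is conjugate to a $C^\infty$ action. There is an integral homology equivalence $B\mathsf T\to ES^1\times_{S^1}LS^3$, where $LS^3$ is the free loop space. Its composition with the projection to $\CP^\infty$ is the Euler class of the action.

\medskip\noindent{\bf (F)} \cite{Eb}, \cite{Ja}. Let $H$ be the Milnor lattice of $z_0^d+\dots+z_n^d$, with $n\ge2$ and $d\geq7$. Its vanishing classes are exactly the $x$ with $x\cdot H=\Z$ and $q(x)=1$. Here $q(x)=x\cdot x/2$ for $n$ even, with the appropriate sign for the form, and $q$ is a quadratic refinement modulo $2$ for $n$ odd.

We also need some classical facts on this lattice. The vanishing classes generate $H$ and form one monodromy orbit, up to sign. Any two are joined by a chain of vanishing classes with consecutive products $\pm1$, because the Dynkin diagram is connected and has simple edges. Finally, $H$ contains two orthogonal hyperbolic planes, since the singularity deforms to $z_0^3+z_1^7+z_2^2+\dots+z_n^2$.

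\medskip
Consider a stable complex structure on a connected $2m$-manifold which is induced by an almost contact structure along the boundary. The only obstruction to making it almost complex, relative to the boundary, lies on a top cell. It is half the difference between the relative top Chern number and the relative Euler number \cite{Th}. Thus, by (B) and (C), a connected stably complex cobordism of dimension at least six between contact manifolds, with non-empty positive end, becomes a Liouville cobordism after removing a ball. We call the new concave sphere an \emph{auxiliary end}.

\subsection{Convex foliations.}
Let $\F=\ker\beta$ be a codimension one foliation of a compact manifold $V$, transverse to $\partial V$, and write $d\beta=\eta\wedge\beta$. For leafwise forms, $d$ is the leafwise differential. We denote leafwise balls by $B(x,r)$. The foliation is \emph{minimal} if every leaf is dense.

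\begin{definition}
A convex structure on $\F$ consists of leafwise $1$-forms $\lambda,\mu$ and a leafwise almost complex structure $J$, such that $\omega=d\lambda$ is compatible with $J$ and $\omega'=d\mu-\eta\wedge\mu$ tames $J$. It is flat on an open set if $d\beta=0$ and $\mu=\lambda$ there.
\end{definition}

Replacing $(\beta,\mu)$ by $(e^g\beta,e^g\mu)$ multiplies $\omega'$ by $e^g$, and we regard this as the same structure. On a flat set any compatible $J$ is allowed, and we may add a leafwise exact form to $\lambda=\mu$.

We say that $V$ \emph{contains} a Weinstein domain $(P,\lambda_P)$ if $P$ embeds in a leaf, inside the flat part, so that $\lambda-c\lambda_P$ is exact for some $c>0$. Using the Liouville flow one sees that this depends only on the deformation class of $P$. The holonomy along $P$ is trivial. So, by Moser's argument, we may assume that $P$ has a neighborhood $P\times(-\varepsilon,\varepsilon)$ on which $\beta=d\theta$ and $\lambda=\mu=c\lambda_P$.

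A \emph{product end} is a boundary component $Y\times\R/\Z$ with a collar on which $\beta=\ell\,d\theta$ and $\lambda=\mu=e^t\alpha$, for a contact form $\alpha$ on $Y$. It is concave or convex according to the direction of $\partial_t$. We call $\ell$ its length. If $\alpha$ is $a$ times the standard form on a sphere, the end is \emph{spherical of size $a$}.

\begin{lemma}\label{criterion}
Let $d\lambda$ be leafwise symplectic, with Liouville field $\zeta$. If $\eta(\zeta)\le0$, there is a convex structure with $\mu=\lambda$.
\end{lemma}
\begin{proof}
Write $\eta=i_{\zeta'}\omega$. For a compatible $J$, the largest eigenvalue of the hermitian form $v\mapsto(\eta\wedge\lambda)(v,Jv)$ is $(\eta(\zeta)+|\zeta\wedge\zeta'|_J)/2$. So $\omega'$ tames $J$ if and only if $|\zeta\wedge\zeta'|_J<2-\eta(\zeta)$. The infimum of the left side over all compatible $J$ is $|\eta(\zeta)|$. Its square is a sum of exponentials along each geodesic of the symmetric space of compatible structures. Hence the admissible $J$ form a non-empty open convex set at each point, and a global choice exists.
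\end{proof}

\begin{lemma}\label{flatten}
A convex structure can be made flat near a transverse arc or circle by changing $\mu$ in a given neighborhood of it. If $V$ is closed there are $r_*,c_*>0$ such that, for any $x$, it can be made flat near $B(x,r_*)$ by a change in an arbitrarily thin neighborhood of a plaque, with $\omega'(v,Jv)\ge c_*|\omega'||v|^2$.
\end{lemma}
\begin{proof}
Take leafwise coordinates $z$ around the transversal, and arrange $\beta=d\theta$. Write $\omega-\omega'=d\sigma$ with $|\sigma|\le C|z|$. Let $\chi$ be a cut-off function equal to $1$ near $z=0$, with $|z||d\chi|$ small on the leaves. Then $\omega'+d(\chi\sigma)=(1-\chi)\omega'+\chi\omega+d\chi\wedge\sigma$ tames $J$, whatever the dependence of $\chi$ on $\theta$. Near the transversal $\mu+\chi\sigma-\lambda$ is leafwise exact, and we remove it by cutting off a primitive. The constants are uniform by compactness.
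\end{proof}

The next lemma explains the name. In dimension three such thickenings are studied in \cite{ET,Ma}.

\begin{lemma}\label{thick}
Let $V$ be closed, with a convex foliation. Extend $\lambda,\mu$ to $V$, and let $f$ be a smooth even function, zero near $0$ and equal to $|t|$ for $|t|\geq1$. If $\varepsilon>0$ is small and $t_0$ is large, then $\hat\lambda=\lambda+t\beta+\varepsilon f(t)\mu$ makes $V\times[-t_0,t_0]$ a Liouville domain. The contact structure on $V\times\{t_0\}$ is homotopic to $(T\F,J)$.
\end{lemma}
\begin{proof}
The form $d\hat\lambda$ is the sum of $dt\wedge(\beta+\varepsilon f'\mu)$ and a form on $V$. The restriction of the latter to $\ker(\beta+\varepsilon f'\mu)$ is
$$d\lambda+\varepsilon f\,(d\mu-\eta\wedge\mu)+\varepsilon(f-tf')\,\eta\wedge\mu .$$
This hyperplane is uniformly close to $T\F$, and the last term is $O(\varepsilon)$. So the restriction tames the projection of $J$, and $d\hat\lambda$ is symplectic. On $V\times\{\pm t_0\}$ the form $\hat\lambda/t_0$ tends to $\pm\beta+\varepsilon\mu$, which is contact and positive for the boundary orientation.
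\end{proof}

Sections \ref{trans} to \ref{topology} are devoted to the proof of the following result.

\begin{theorem}\label{block}
Let $P$ be a connected Weinstein domain of dimension $2n\ge4$, regarded as a page in the contact manifold $M=\partial(P\times D^2)$. There exist
\begin{enumerate}
\item a closed $(2n+1)$-manifold $N$ with a convex foliation containing $P$,
\item a cobordism $T$ from $N$ to $M$, with an almost complex structure inducing the given almost contact structures on $N$ and $M$, which is a product over a neighborhood of $P$,
\end{enumerate}
such that the inclusion $M^\circ\subset T^\circ$ is a homotopy equivalence.
\end{theorem}
Here and below, $^\circ$ denotes the complement of $P$ or of $P\times[0,1]$. We remove a thin open neighborhood instead when compactness is needed.

\section{Proof of the main result.}\label{proof}

Let $K$ be a compact connected oriented $(2n+1)$-manifold with non-empty boundary. We call \emph{block} a cobordism obtained by attaching $K\times I$ to a collar of $\partial_-W$ along $\partial K\times I$. For $K=D^{2n+1}$ this is a handle of index $2n+1$.

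\begin{proposition}\label{blocks}
Blocks are realizable.
\end{proposition}
\begin{proof}
Let $Y$ be the negative end and $\Sigma=\partial K\times\{0\}\subset Y$. By (D) we may take $\Sigma$ convex. The upper face $K\times\{1\}$ has an almost contact structure which continues the contact structure on the upper side of $\Sigma$. Its class relative to the boundary determines the class of $J$. We make it contact by (B), and take $\mathcal C$ and $P$ as in (D).

\emph{Step 1.} The dividing set $\Gamma$ has a standard neighborhood $\Gamma\times D^2$ in $Y$, meeting $\Sigma$ in $\Gamma\times I$. Attach along it $\mathcal C\times D^2=(\mathcal C\times I)\times I$, with the product Liouville form. The upper face of this piece is the contactization of $\mathcal C$, so we have realized the corresponding part of $K\times I$. In the new positive end $\Sigma$ is replaced by a convex hypersurface whose regions are $R_\pm\cup\mathcal C$. This is the boundary of the handlebody. So we are reduced to the case $K=P\times I\cong M^\circ$.

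\emph{Step 2.} Take $N$ and $T$ from Theorem \ref{block}, and the Liouville domain of Lemma \ref{thick}. Near $P\times\{\theta=0\}$ its form is $(1+\varepsilon f(t))\lambda_P+t\,d\theta$. Subtract $d(\chi\,t\theta/2)$, where $\chi$ is a product of cut-off functions, equal to $1$ near $P\times\{t=\theta=0\}$ and supported where $f=0$. The domain now has a Liouville subdomain $P\times D^2$. If $\mathrm{Sk}$ denotes the skeleton of $P$, the Liouville field is tangent to $\mathrm{Sk}\times\{\theta=0\}$, and its $t$-component there has the sign of $t$. Thus small neighborhoods $O_\pm\subset\partial(P\times D^2)$ of the skeleta of the two pages $\{\theta=0,\ \pm t>0\}$ flow to $N\times\{\pm t_0\}$.

Remove $P\times D^2$ and the forward orbits of $O_\pm$. What remains is diffeomorphic to $N^\circ\times I$. The Liouville field is tangent to the walls of the two tubes, points outwards along the two faces, and points inwards along $M\setminus(O_+\cup O_-)$.

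The complement in $M$ of the two skeleta is the invariant neighborhood $\Sigma\times\R$ of $\Sigma=\partial(P\times I)$. It embeds in any neighborhood of $\Sigma$ in $Y$, by cutting off the transverse contact vector field. So, after scaling, we can attach $N^\circ\times I$ to a collar of $Y$ along $\Sigma\times I$ and round the corners. We obtain a Liouville cobordism, whose upper face has the almost contact structure of $N^\circ$.

\emph{Step 3.} By duality $H_*(T^\circ,N^\circ;\Z[\pi_1P])=0$; in particular $\pi_1N^\circ\to\pi_1T^\circ$ is onto. Therefore gluing a copy of $T^\circ$ to each face of $N^\circ\times I$ gives an $h$-cobordism of $M^\circ$, relative to the boundary. Adding the inverse $h$-cobordism on the lower side, we obtain $M^\circ\times I=K\times I$, by the $s$-cobordism theorem.

Since $M^\circ\subset T^\circ$ is a homotopy equivalence, $T^\circ$ is built on $N^\circ$ with handles of index at most $3$ \cite{Wa1}. The same is true of the inverse $h$-cobordism. The almost complex structure of the upper copy of $T^\circ$ extends that of $N^\circ\times I$, and it induces the structure of the handlebody on the upper face. So it extends to $K\times I$ in the class of $J$. As $3\le n+1$, (A) realizes the remaining handles.
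\end{proof}

We now show that blocks are enough. In the next lemma cobordisms are read downwards, starting from $\partial_+W$. Then a block is $K\times I$ attached along $K\times\partial I$, and (A) provides all handles of index at least $n+1$. A \emph{trivial $1$-handle} is an orientable $1$-handle attached to a small ball of $\partial_-W$.

\begin{lemma}\label{trivial}
Let $W$ be connected and oriented, with both ends non-empty. Then the union $W'$ of $W$ and a trivial $1$-handle is realizable.
\end{lemma}
\begin{proof}
Build $W$ downwards, with handles of indices $1,\dots,2n+1$ in increasing order. Let $W_j$ be the union of a collar of $\partial_+W$ and the first $j$ handles, and let $W_j'$ be $W_j$ with a trivial $1$-handle. A $1$-handle is a block, so $W_0'$ is realizable. For the same reason the passage from $W_j'$ to $W_{j+1}'$ is realizable if the new handle has index $1$. By (A) it is realizable if the index is at least $n+1$.

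Suppose that the new handle $h$ has index $2\le c\le n$. At this stage $\partial_-W_j$ is connected. Put
$$K=(S^1\times D^{2n})\ \natural\ (S^{c-1}\times D^{2n+2-c}).$$
Attach $K\times\{1\}$ along a circle running once over the trivial handle, joined by an arc to the attaching region of $h$. Attach $K\times\{-1\}$ along a standard copy of $K$ in a small ball. This is the same as attaching a $2$-handle which cancels the trivial handle, then $h$, and then a new trivial $1$-handle. The result is $W_{j+1}'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first find a Liouville domain $U\subset\C^{n+1}$, in the homotopy class of the standard complex structure, which is a tubular neighborhood of a closed connected submanifold of codimension two. It will be the product of an annulus with a Liouville domain $M_0\times I$ of dimension $2n$.

For $n\ge3$ take $M_0=S^{2n-1}$ and use induction on $n$. For $n=2$ take for $M_0$ a hyperbolic torus bundle \cite{Ge,Mi}. The tangent bundle of this Liouville domain is trivial as a complex bundle, so its $\mathrm{spin}^c$ structure comes from a spin structure of $M_0$. Every spin $3$-manifold embeds in $\R^5$ compatibly with its spin structure, since it bounds a spin $2$-handlebody. Hence $U$ embeds in $\R^5\times S^1\subset\C^3$ with the correct $\mathrm{spin}^c$ structure, which in dimension six determines the almost complex structure.

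Place $U$ in a ball of $W$ on which $J$ is standard. It suffices to show that $W\setminus\mathrm{int}\,U$ is realizable, with $\partial U$ added to the negative end. Let $K_0$ be a connected Seifert hypersurface for $U$ in the ball. It does not separate. Let $K=K_0\#(S^1\times S^{2n})$ be obtained by adding a small unknotted tube to $K_0$. Then $W\setminus\mathrm{int}\,U$ is the block of $K$, followed by the complement of a neighborhood of $K$. This complement is a connected cobordism with a trivial $1$-handle, namely the inside of the tube. Proposition \ref{blocks} and Lemma \ref{trivial} finish the proof.
\end{proof}

\section{Transversality results.}\label{trans}

In this section and the next, $V$ is compact and connected, with a convex foliation whose leaves have dimension $2m\ge6$. Its boundary is either empty or a union of concave product ends. On the trivial line bundle we use the connection $\nabla=d-ik\lambda$. Constants do not depend on $k$.

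\subsection{The hypersurface.}
\begin{proposition}\label{sections}
There are $C,\kappa>0$ and, for large $k$, functions $s:V\to\C$ such that
\begin{enumerate}
\item $|\nabla^js|\le Ck^{j/2}$ for $j\le2$,
\item $|\db s|\le C$ and $|\nabla\db s|\le Ck^{1/2}$ along the leaves,
\item $|\partial s|\ge\kappa k^{1/2}$ along the leaves wherever $|s|\le\kappa$.
\end{enumerate}
On $\partial V$, property (3) also holds along the contact distribution $\xi$.
\end{proposition}
\begin{proof}
For closed $V$ compare \cite{IM}. We use Mohsen's theorem \cite[\S2.2]{Mo}. It says that approximately holomorphic sections on a prequantized almost K\"ahler manifold can be made uniformly transverse to zero along the Levi distribution of a compact real hypersurface, by an arbitrarily small approximately holomorphic perturbation.

Extend the collars of $V$. The form $d(\lambda+p\beta)$ is symplectic near $p=0$ on $V\times\R$. Extend $J$ compatibly, so that $T\F$ is the Levi distribution of $V$. Near an end we take the product structure on $(\R\times Y)\times T^*S^1$. Mohsen's theorem gives a section on $\R\times Y$ which is uniformly transverse along $\xi$ over $\{0\}\times Y$. Multiply it by the holomorphic section $e^{-kp^2/2}$ and by a fixed cut-off function. Now apply the theorem again, to the rounded boundary of a thin neighborhood of $V$ in $\{p\le0\}$. If the perturbation is small, transversality along $\xi$ survives.
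\end{proof}

The set $Z=s^{-1}(0)$ is a submanifold transverse to $\F$. The tangent spaces of its leaves are within $O(k^{-1/2})$ of complex subspaces. So $Z$ inherits a convex foliation, which is flat where that of $V$ is.

\begin{lemma}\label{morse}
The pair $(V,Z)$ is $(m-1)$-connected if $V$ is closed, and $(m-2)$-connected in general. If $Y$ is a leaf of $\partial V$, then $Y\cap\{|s|\ge\kappa/2\}$ is built from its boundary with cells of dimension at least $m-1$.
\end{lemma}
\begin{proof}
This is the argument of \cite{Do}. The set $\{|s|\le\kappa/2\}$ is a tubular neighborhood of $Z$. Outside it put $\phi=\log|s|^2$. Since $d(\nabla s/s)=-ik\omega$, the estimates give
$$\mathrm{Hess}\,\phi(v,v)+\mathrm{Hess}\,\phi(Jv,Jv)=\bigl(-2k+O(k^{1/2})\bigr)|v|^2\qquad(v\in T\F).$$
Restricting $\phi$ to $\partial V$ or to $Y$ changes the Hessian by $O(k^{1/2})$. So the Hessian is not non-negative on any complex line of $T\F$, respectively of $\xi$. After a small perturbation, the critical points have index at least $m$ on $V$, and at least $m-1$ on $\partial V$ and on $Y$. The lemma follows by Morse theory for manifolds with boundary.
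\end{proof}

\subsection{Closing the ends.}
The boundary of $Z$ is a family of bindings of Giroux--Mohsen open books \cite{Gi}. We fill it with the pages. This is the step in which overtwistedness disappears.

\begin{proposition}\label{close}
The union $V'$ of $Z$ and $\{x\in\partial V:s(x)\in[0,\infty)\}$ is a closed manifold with a convex foliation $\F'$ extending that of $Z$. The inclusion $V'\to V$ is $(m-2)$-connected, and $T\F'\oplus\C\cong T\F|_{V'}$.
\end{proposition}
\begin{proof}
On a leaf $(Y,\alpha)$ of $\partial V$ write $s=u+iv$. Put $F=\{v=0,\ u\ge0\}$ and $\Gamma=\{s=0\}$, and let $R$ be the Reeb field. We have $ds(R)=iks+O(k^{1/2})$. At the points of $F$,
$$e^{(m-1)u}\,dv\wedge d(e^{-u}\alpha)^{m-1}=\Bigl(ku+O(k^{1/2})+c\bigl(|\partial_\xi s|^2-|\db_\xi s|^2\bigr)\Bigr)\,\alpha\wedge d\alpha^{m-1},$$
with $c>0$ a constant. The coefficient is positive: use the first term if $u\geq\kappa$, and transversality if $u\le\kappa$. So $F$ is a manifold, and $e^{-u}\alpha$ is a Liouville form on it. It induces the contact form $\alpha|_\Gamma$, and the boundary is convex because $du\wedge dv\wedge\alpha\wedge d\alpha^{m-2}>0$ along $\Gamma$. The leaves of $Z$ have concave boundary with the same contact form. Gluing along Liouville collars, smoothly in $\theta$, gives the foliation, flat on the new part.

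The page is the symplectic hypersurface $\{t=-u\}$ over $F$ in the symplectization of $Y$. Along $\Gamma$ the two Liouville vectors $w$ satisfy the same affine condition $i_w\omega|_\Gamma=\alpha|_\Gamma$, so the tangent spaces on the two sides are joined by symplectic hyperplanes. The normal bundle is trivial, because $V'$ bounds the preimage of a ray under $s$.

Finally, $\arg s$ is a fibration on $Y\cap\{|s|\ge\kappa/2\}$: it increases along $R$, and it is a submersion on the boundary. By Lemma \ref{morse} the pair $(F,\Gamma)$ is $(m-2)$-connected. Hence so are $Z\to V'$, $Z\to V$ and $V'\to V$.
\end{proof}

\section{Local results.}\label{local}

Norms of sections are taken in the rescaled metric associated with $k\omega$.

\subsection{Holomorphic models.}
Let $U$ be a Stein domain in a leaf, whose Liouville form differs from $\lambda$ by an exact form. Our line bundle then has a holomorphic frame of norm $e^{-k\rho}$, where $\rho$ is the K\"ahler potential. Fix sublevel sets $U_1\Subset U_2\Subset U$ of $\rho$.

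\begin{lemma}\label{hormander}
For large $k$, every smooth section $s$ over $U$ has a holomorphic approximation $f$ with $|s-f|_{C^1(U_2)}\le C|\db s|_{C^1(U)}$.
\end{lemma}
\begin{proof}
We use the argument of \cite{BC}. Let $w=s-f$ be orthogonal to the holomorphic sections. For $x\in U_2$, let $\psi$ be a smoothing of $\delta$ times the rescaled distance to $x$, with first and second derivatives $O(\delta)$. Then $we^{-\psi}$ is orthogonal to the holomorphic sections for the weight $e^{\psi}$. For small $\delta$, H\"ormander's estimate gives
$$\int|w|^2e^{-\psi}\le C\int\bigl(|\db s|^2+\delta^2|w|^2\bigr)e^{-\psi}.$$
Absorb the last term, note that $\int e^{-\psi}$ is bounded independently of $k$, and apply the interior elliptic estimate at $x$.
\end{proof}

Assume now either that $J$ is the complex structure of $U$, or that $U$ is a Darboux ball of small radius $r$ whose complex structure is $J$ at the center. In the second case $|\db s|_{C^1}=O(r+k^{-1/2})$ for the structure of $U$, and the constant in Lemma \ref{hormander} is independent of $r$, by scaling. In both cases $f$ is as close to $s$ as we wish. We regard $f$ as a function, with $|f|\le Ce^{k\rho}$ on $U_2$.

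\begin{lemma}\label{pencil}
Let $h$, depending on $k$, be holomorphic on $U$ and have at most finitely many singular zeros. Suppose that $|h|e^{-k\rho}$ is exponentially small in $k$ outside a smaller sublevel set than $U_1$. For large $k$ there is a compactly supported isotopy of $Z\cap U$ in $U$, through exact symplectic embeddings, to a hypersurface which equals $\{f+th=0\}$ in $U_1$, for some $t$ close to $1$. It moves points by $O(k^{-1/2})$ on compact subsets of any fixed open set where $|h|e^{-k\rho}$ is exponentially small.
\end{lemma}
\begin{proof}
First deform $s$ linearly, with a cut-off function, to a section equal to $f$ on a sublevel set slightly larger than $U_1$. Adding a tiny generic constant, we may assume that $f$ is transverse to zero on $\{h=0\}$ and non-zero at its singular points. Then add $t\chi h$, where $\chi=1$ near $U_1$ and $|t|\le2$. Outside $U_1$ all these perturbations are small, so the zero sets are smooth and symplectic. In $U_1$ the zero set of $f+th$ is smooth unless $t$ is one of the countably many critical values of $-f/h$. Join $0$ to a point near $1$ by a circular arc avoiding them.

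The symplectically orthogonal velocity field of this family of hypersurfaces gives the isotopy. It vanishes where the family is constant. Wherever the perturbation is small, it is bounded in the rescaled metric.
\end{proof}

\begin{corollary}\label{contain}
Let $Q$ be a Weinstein domain of dimension $2m-2$. If $V$ contains $Q\times D^2$, then, for a suitable $J$ and large $k$, $Z$ contains $Q$. The two embeddings of $Q$ are homotopic in the leaf of $V$.
\end{corollary}
\begin{proof}
By (A) we may assume that $Q=\{\rho_Q\le0\}$ is Stein, and that $V$ contains $U=\{\rho\le6b\}$, where $\rho=\rho_Q+|z|^2$ and $b>0$ is small. Choose $J$ to be the complex structure on $U$. Apply Lemma \ref{pencil} with $h=e^{3bk}z$ and $U_1=\{\rho\le4b\}$. On $\{\rho\le2b\}$ the function $e^{-3bk}f$ tends to zero. So the final hypersurface contains a graph over $\{\rho_Q\le b\}$ which tends to the zero section, and Moser's argument applies.
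\end{proof}

\subsection{Milnor domains.}
\begin{proposition}\label{milnor}
There is $A\ge2$, depending only on $m$, with the following property. Let $r$ be small and $k$ large in terms of $r$. For every $x$ at distance more than $Ar$ from $\partial V$ there is a compact domain $X(x,r)$ with
$$Z\cap B(x,r)\subset X(x,r)\subset Z\cap B(x,Ar),$$
diffeomorphic to the Milnor fibre of $z_1^d+\dots+z_m^d$ for some $d\ge7$. Each vanishing class is represented by a Lagrangian sphere $S\subset X(x,r)$ such that
\begin{enumerate}
\item another such sphere meets $S$ transversely at a single point,
\item the trivialization $T\F|_S\cong(TS\oplus\R)\otimes\C\cong\C^m$ extends over a contraction of $S$ in $B(x,Ar)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Rescale a Darboux chart so that $B(x,r)\subset\{|z|\le1/2\}$. The weight becomes $e^{-k'|z|^2}$, with $k'$ a constant multiple of $kr^2$. Put
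$$h=\sum_{j=1}^m(z_j/2)^d,\qquad d=\lceil32mk'\rceil,\qquad R=4\sqrt m.$$
The weighted norm of $h$ is exponentially small for $|z|\le1$, and also for $|z|\geq R_1$, where $R_1>R$ depends only on $m$. Apply Lemma \ref{pencil} on a ball of radius $2R_1$. Let $X(x,r)$ be the preimage, under the isotopy, of $\{f+th=0,\ |z|\le R\}$. The two inclusions follow.

Consider the hypersurfaces $\{h+wf+p=0,\ |z|\le R\}$, where $|w|<2$ and $p$ is a cubic polynomial with coefficients of modulus less than $1$. On $|z|=R$ some $|z_j|$ is at least $4$, so $|dh|\ge e^{22mk'}$. On the other hand $wf+p$ and its differential are $O(k'e^{16mk'})$. By Euler's identity, at a zero on this sphere the radial derivative of $h+wf+p$ is $O(k'^2e^{16mk'})$. Hence its differential does not vanish on the complex tangent space of the sphere. So all the hypersurfaces are smooth along the sphere and transverse to it.

The singular ones are therefore parametrized by a proper analytic subset. The smooth ones form a connected family of Stein domains, containing both ours and the Milnor fibre of $h$. The family contains an $A_2$ degeneration. Near it there are two Lagrangian vanishing spheres meeting once, and they satisfy (2) because they bound Lagrangian thimbles. Transport them along paths of the family, using Moser's argument in the completions and contracting by the Liouville flow. As the monodromy is transitive, we obtain every vanishing class.
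\end{proof}

We call $X(x,r)$ a \emph{Milnor domain}. A contraction of one of these spheres in the ball will be called a \emph{thimble}. The next result is a hyperplane theorem proved by Lefschetz's method.

\begin{proposition}\label{lefschetz}
Let $V$ be closed, $\hat L$ a leaf of $V$ and $L=Z\cap\hat L$. For $r$ small and $k$ large, $L$ is connected and non-empty, and $\pi_m(\hat L,L)$ is generated over $\pi_1$ by thimbles of the domains $X(x,r)$ with $x\in\hat L$. If $\hat L$ is dense, these thimbles also generate $\pi_m(V,Z)$.
\end{proposition}
\begin{proof}
By Proposition \ref{sections}, in a foliated chart $Z$ has a tangent vector field of bounded length which projects to $\partial_\theta$. Its flow deforms the intersection of $Z$ with the ball of radius $r/C$ of $V$ around $x$ into $X(x,r)$, inside the ball of radius $Ar$. The Milnor fibre is a non-empty wedge of $(m-1)$-spheres. So small spheres in $Z$ of dimension less than $m-1$ bound small discs in $Z$, and small $(m-1)$-spheres are homotopic to sums of vanishing spheres. The centers $x$ may be taken in any dense set.

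Given a map $(D^j,\partial D^j)\to(V,Z)$ with $j\le m$, triangulate the disc finely. Push the skeleta into $Z$ one at a time, up to dimension $m-1$. This uses the previous observation at finitely many fixed scales, the last one being $r$. The new map is $C^0$-close to the old one, and so homotopic to it. If $j=m$, each $m$-simplex contributes a sum of thimbles. The same argument works inside $\hat L$, and for $j\le1$ it shows that $L$ is connected and non-empty.
\end{proof}

\begin{corollary}\label{minimal}
If the foliation of $V$ is minimal, so is that of $Z$ when $V$ is closed, and that of $V'$ in general.
\end{corollary}
\begin{proof}
The closed case is immediate, since $Z$ is transverse to $\F$. In general, fix a product collar of $\partial V$. The case $j=1$ of the previous argument shows that two points of $Z$ outside the collar which lie in one leaf of $V$ lie in one leaf of $Z$. Every leaf of $V'$ leaves the collar, for otherwise it would be a closed exact symplectic manifold. So every leaf is dense outside the collar, and therefore dense everywhere.
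\end{proof}

\section{The ambient foliation.}\label{ambient}

\begin{proposition}\label{amb}
Let $Q$ be a connected Weinstein domain of dimension $2n+2$, and $\Lambda=\Z[\pi_1Q]$. There are a closed manifold $V$ with a minimal convex foliation of leaf dimension $2n+2$ containing $Q$, and a map $\varphi:V\to Q$, such that
\begin{enumerate}
\item $\varphi$ is homotopic to the identity on $Q$,
\item $H_j(\varphi;\Lambda)=0$ for $j\le n+1$,
\item $T\F$ is stably isomorphic to $\varphi^*TQ$.
\end{enumerate}
\end{proposition}

We first construct a foliation with concave product ends and leaves of very large dimension $2m$. ``In the range'' means in degrees at most $2n+6$. Removing a tubular neighborhood of a circle changes nothing in the range. We do not keep track of auxiliary ends, which give concave product ends.

A convex spherical end can be glued to a concave one if it has smaller size and larger length. Indeed, we insert a piece of the symplectization along which $\beta=e^gd\theta$, with $g$ decreasing, so that $\eta(\zeta)\le0$. Also, $(\lambda,\mu)$ and $\beta$ can be multiplied by independent positive constants. Finally, by Lemma \ref{flatten} and Darboux's theorem, removing a small tube around a closed transversal creates a concave spherical end.

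\begin{lemma}\label{thompson}
Let $B$ be a connected Weinstein domain of dimension $2n+2$. There is a compact manifold $V_B$ with a minimal convex foliation containing $B\times D^{2m-2n-2}$, with one convex spherical end and otherwise only concave product ends. It has a map to $B$, constant on the convex end and homotopic to the identity on $B$, which is an isomorphism on homology with coefficients $\Z[\pi_1B]$ in the range.
\end{lemma}
\begin{proof}
The space $ES^1\times_{S^1}LS^3$ is simply connected, so the map in (E) is acyclic. Pull it back along the section over $\CP^\infty$ given by a constant loop. We obtain an acyclic map $\mathfrak B\to\CP^\infty$. The space $\mathfrak B$ fibres over $B\mathsf T$ with connected fibre $\Omega LS^3$. So it has finite skeleta, and it carries a smooth flat circle bundle with minimal holonomy. The total space of this bundle is the homotopy fibre of $\mathfrak B\to\CP^\infty$, which is acyclic.

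Take a $(2m+1)$-dimensional thickening of the $(2n+8)$-skeleton of $B\times\mathfrak B$, with tangent bundle stably pulled back from $B$. Its boundary is a closed stably complex manifold, equivalent to $B\times\mathfrak B$ in the range. By general position $B\times D^{2m-2n-2}$ embeds in it, with its complex structure and over a point of $\mathfrak B$. Remove a ball and put the standard contact structure on the boundary. By (C), the Liouville form of $B\times D^{2m-2n-2}$ extends to this manifold, with an auxiliary end.

Let $V_B$ be the flat circle bundle over it, with the pulled back form $\lambda$. Choose $\beta$ closed over $B\times D^{2m-2n-2}$ and over the collars and balls of (C). Replace $\beta$ by $e^{-Cg}\beta$ with $C$ large. Then $\eta(\zeta)\le0$, and Lemma \ref{criterion} applies.
\end{proof}

The next piece is inspired by Hirsch's foliation \cite{Hi}. It compensates for the growth of the size along a Liouville cobordism.

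\begin{lemma}\label{gain}
For every integer $l\ge1$ there is a convex foliation on a compact manifold $V_l$, equivalent to a circle in the range, with concave auxiliary ends and two spherical ends. One is concave, of size and length $1$, and its circle generates $H_1(V_l)$. The other is convex, of size at most $C/l$ and length at least $l$. Every leaf meets every end.
\end{lemma}
\begin{proof}
Let $Y$ be the unit cotangent bundle of the flat torus $\mathbb T^m$. We fix two Liouville cobordisms with auxiliary ends. The first, $W_0$, goes from the standard sphere to $Y$ and is contractible in the range. It is obtained by interior surgeries on the punctured disc cotangent bundle. The second, $W_1$, goes from $Y$ to the standard sphere. It is the punctured disc cotangent bundle turned upside down, so $Y\to W_1$ is an equivalence in the range.

Let $\Phi$ be $(l+1)$ times the identity matrix plus a nilpotent Jordan block. Its cokernel is cyclic of order $d=(l+1)^m$, and $\|\Phi^{-1}\|\le1/l$. Take the covering of $W_1$ corresponding to $\Phi\Z^m$. Its positive end consists of $d$ spheres, permuted cyclically. Its negative end is a bundle of ellipsoids in $T^*\mathbb T^m$ which encloses the ball bundle of radius $l$. Divide the form by $l$, and extend the negative end down to $Y$.

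Now take the mapping torus of a generator of the deck group, with $\beta=d\theta$. The convex end is spherical, of size $O(1/l)$ and length $d$. On $Y$ the generator acts by a translation, so the concave end is identified with $Y\times S^1$ by translations. Its inclusion is an equivalence in the range. Glue $W_0\times S^1$ to it, and normalize the size of the concave sphere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amb}]
Apply Lemma \ref{thompson} to $B=S^1\times D^{2n+1}$. The circle of the convex end is null-homologous in $V_B$. A generator of $H_1(V_B)$ is represented by a closed transversal, since we may add many turns around the fibre. Remove a tube around it, and scale so that the convex end has size less than $1$ and length $1$. For large $l$ we can glue the convex end of this piece to the concave spherical end of $V_l$, and the convex end of $V_l$ to the boundary of the tube.

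Call the result $V_*$. In its Mayer--Vietoris sequence, the circles of the two gluing hypersurfaces map to $(1,0)$ and $(d,1)$ in $H_1(V_l)\oplus H_1(V_B)$. So $V_*$ has the homology of a circle in the range. A generator is a closed transversal which crosses each gluing hypersurface once; it exists because we can wind around the fibres in each piece. Remove a tube around it, and glue in $V_Q$, suitably scaled.

We obtain a manifold $V^{(m)}$ with a convex foliation and only concave product ends. Every leaf meets $V_Q$ and is dense in it, so the foliation is minimal. The map $V_Q\to Q$ extends by a constant, and $H_j(V^{(m)},Q;\Lambda)=0$ in the range. The same is true with integer coefficients. By obstruction theory, the tangent bundle of the foliation is stably the pull-back of $TQ$ over the $(2n+4)$-skeleton.

Apply Proposition \ref{close} once, and then take hypersurfaces until the leaves have dimension $2n+2$. By Lemma \ref{morse} the inclusion of the final manifold $V$ in $V^{(m)}$ is $(n+1)$-connected. All the normal bundles are trivial, and $\dim V=2n+3$. Corollaries \ref{contain} and \ref{minimal} give the remaining properties.
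\end{proof}

\section{Topological considerations.}\label{topology}

We prove Theorem \ref{block}. Put $\pi=\pi_1P$, $\Lambda=\Z[\pi]$ with its usual involution, and $\epsilon=(-1)^n$. We follow the pattern of surgery theory \cite{Wa2,Kr}, which was applied to Stein fillings in \cite{BCS}. The difficulty is that here the surgeries must take place on Lagrangian spheres.

\subsection{The cobordism.}
Let $P'$ be obtained from $P$ by attaching a Weinstein handle along the boundary of each critical cocore $D_j$, which closes it up to a Lagrangian sphere $C_j$. Let $Q$ be $P'\times D^2$ with a critical handle attached along a copy of each $C_j$. Then $P\subset Q$ is a homotopy equivalence, and $C_j$ is null-homotopic in $Q$.

Take $V$ from Proposition \ref{amb}, regard $\varphi$ as a map to $P$, and let $N=s^{-1}(0)$. By Corollary \ref{contain}, $N$ contains $P'$. We fix beforehand small radii with
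$$2Ar_0\le r_1,\qquad r_2=10Ar_1,\qquad 2Ar_2<r_*.$$
Let $\hat L$ be a leaf of $V$ which does not contain $P'$, and $L=N\cap\hat L$. The leaf $L$ is dense and contains parallel copies of $P'$, so $\pi_1L\to\pi$ is onto.

The manifold $N$ bounds the preimage under $s$ of a generic ray. Remove from this preimage a copy of $P\times D^2$ lying in the collar over $P$. We get a cobordism $T$ from $N$ to $M$, a product over $P$, with a map $\varphi:T\to P$. Its stable complex structure is given by the bundle $E=\varphi^*TP\oplus\C$; we compose with an automorphism pulled back from $P$ to make it standard over $P$. On $\partial T$ the bundle $E$ is the sum of $\C$ and the given hyperplane field, so $E^*$ has a preferred section there. Let $c_T$ be the relative top Chern number of $E^*$.

By surgery below the middle dimension we make $\varphi:T^\circ\to P$ $(n+1)$-connected. Then $(T^\circ,M^\circ)$ is $n$-connected, since $M^\circ\simeq P$. The inclusions $N^\circ\to N\to V$ are $n$-connected, so $H_j(T^\circ,N^\circ;\Lambda)=0$ for $j\le n$. By duality the only non-zero group is
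$$H=H_{n+1}(T^\circ,N^\circ;\Lambda),$$
and it is stably free \cite[Lemma 2.3]{Wa2}. After connected sums with $S^{n+1}\times S^{n+1}$, which do not change $c_T$, it has a basis $e_1,\dots,e_\nu$ with $\nu\ge|c_T|$. The relative Euler number is $\pm\nu$, so $\nu\equiv c_T$ modulo $2$. Choose signs $\sigma_i$ with $\sum\sigma_i=c_T$.

\subsection{Surgery on vanishing spheres.}
A Lagrangian sphere of $N$ is \emph{small} if it lies in a leafwise ball of radius $r_*$. A \emph{vanishing sphere} is a sphere of $L$ obtained by Hamiltonian isotopies and Dehn twists along small spheres, starting from a small one which has a partner as in Proposition \ref{milnor}(1). The Dehn twist along a vanishing sphere takes vanishing spheres to vanishing spheres.

Let $S$ be a Lagrangian sphere in a leaf, and $\sigma=\pm1$. We can cut $N$ along a Weinstein neighborhood of $S$ and reglue by $\tau_S^\sigma$; this is the surgery of \cite{MT}. Its trace is a collar of $N$ with a Lefschetz critical point inserted, the orientation of the base being reversed if $\sigma=-1$. It is thus an $(n+1)$-handle attached along $S$. We call it a \emph{$\sigma$-handle}. The trace has a stable complex structure, whose bundle $E$ is trivialized over the handle by extending $E|_S\cong(TS\oplus\R)\otimes\C$. The differential of the fibration is a section of $E^*$ with one zero, of index $\sigma$. At the two ends its kernel is tangent to the leaves.

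\begin{lemma}\label{surgery}
Let $S_1,\dots,S_\nu$ be vanishing spheres, pushed off $L$ by positive amounts, each much smaller than the previous one. The almost contact manifold obtained by surgery on them, with any signs, has a convex foliation in its homotopy class which is unchanged near $P$.
\end{lemma}
\begin{proof}
A small sphere can be pushed to a Lagrangian sphere in any nearby leaf, by Reeb stability and Moser's argument. By Lemma \ref{flatten}, applied in $V$, we make the structure flat near it. The constant $c_*$ is uniform and $k$ is large, so the restriction to $N$ is still convex. The sphere then has a product neighborhood on which $\lambda=\mu$ is the canonical form. The Dehn twist is exact, so the structure survives regluing. All this takes place in an arbitrarily thin slab.

If $S=w(\delta)$, with $\delta$ small and $w$ a word in small twists, then $\tau_S=w\tau_\delta w^{-1}$. Surgery on $S$ is therefore equivalent to surgery on the letters of this word, in order, at increasing heights. We perform these small surgeries in disjoint slabs.
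\end{proof}

A \emph{cap} for a vanishing sphere $S$ is a map of $D^{n+1}$ to $T^\circ$, bounding $S$, over which the above trivialization of $E$ extends. By the Smale--Hirsch theorem a cap is homotopic to the core of an immersed $\sigma$-handle compatible with the stable complex structures, for either sign. The core has a self-intersection $\fm\in\Lambda/\{a+\epsilon\bar a\}$.

Put $G=H_{n+1}(T^\circ,L;\Lambda)$ and let $p:G\to H$ be the natural map. Let $\Delta\subset G$ be the set of classes of capped vanishing spheres, with all orientations and base paths. Let $b(x,y)\in\Lambda$ be the intersection of $x$ with $y$, after the boundary of $y$ is pushed slightly off $L$ in the positive direction. Then
$$x\cdot y=b(x,y)+\epsilon\,\overline{b(y,x)}$$
is, up to sign, the intersection of the boundaries in $L$. With the signs suitably normalized, an immersed $\sigma$-handle in the class $x$ satisfies
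\begin{equation}\label{self}
b(x,x)=\sigma^n+\fm-\epsilon\bar\fm .
\end{equation}
This is the usual formula for self-intersections. The first term is the Euler number of the transverse push-off relative to the framing of the handle.

For $\delta\in\Delta$, the map $\tau_\delta(x)=x-(x\cdot\delta)\delta$ and its inverse preserve $\Delta$. Indeed, an immersed handle on $\delta$ gives an immersion in $T$ of a Lefschetz fibration with vanishing cycle $\delta$. Transporting a vanishing sphere $S$ around the critical value sweeps out a Lagrangian cylinder from $\tau_\delta^{\pm1}(S)$ to $S$. Its union with a cap of $S$ is a cap, in the class given by the Picard--Lefschetz formula.

\begin{proposition}\label{handles}
There are immersed $\sigma_i$-handles on vanishing spheres $S_i$, with classes $x_i$, such that $p(x_i)=e_i$, $b(x_j,x_i)=0$ for $i<j$, and all the self-intersections vanish.
\end{proposition}

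\begin{proof}[Proof of Theorem \ref{block}]
Push the spheres off $L$ as in Lemma \ref{surgery}. All intersections and self-intersections of the cores vanish, and $\dim T\ge6$. By the Whitney trick the handles can be embedded disjointly. Remove them and a collar of $N$. We are left with a cobordism $T_1$ from the surgered manifold $N_1$ to $M$, a product over $P$, with $\pi_1T_1^\circ=\pi$ and $H_*(T_1^\circ,N_1^\circ;\Lambda)=0$. By duality $M^\circ\subset T_1^\circ$ is a homotopy equivalence. The relative Chern number of $T_1$ is $c_T-\sum\sigma_i=0$, and its relative Euler number is zero too. So its stable complex structure comes from an almost complex structure with the required boundary values. By Lemma \ref{surgery}, $N_1$ and $T_1$ satisfy the theorem.
\end{proof}

\subsection{The lattice of vanishing spheres.}
It remains to prove Proposition \ref{handles}. For the conjugacy of vanishing cycles in closed symplectic manifolds, see \cite{AMP}. Call two elements of $\Delta$ \emph{adjacent} if their product is $\pm1$. The following lemma is the classical calculation with Eichler transformations.

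\begin{lemma}\label{eichler}
Let $\cS\subset\Delta$ be connected under adjacency. Let $u\in G$ satisfy $u\cdot u=0$, $u\cdot\cS=0$, and $\gamma+u\in\Delta$ for some $\gamma\in\cS$. Let $x\in\Delta$ satisfy $u\cdot x=1$. Then:
\begin{enumerate}
\item $\gamma+u\in\Delta$ for all $\gamma\in\cS$;
\item for $y$ in the $\Z$-span of $\cS$ there is $a\in\Lambda$ with $x+y+au\in\Delta$;
\item $x+(c-\epsilon\bar c)u\in\Delta$ whenever $c$ is an integer combination of products of elements of $\cS$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma$ and $\gamma'$ are adjacent, some word in $\tau_\gamma,\tau_{\gamma'}$ takes $\gamma$ to $\gamma'$, and it fixes $u$. This gives (1). On the affine set $\{u\cdot x=1\}$ we compute
$$\tau_\gamma^{-1}\tau_{\gamma+u}(x)=x+\gamma-(x\cdot\gamma+\epsilon)u ,$$
which gives (2). The commutator of two such maps is the translation by $\pm(\gamma\cdot\gamma'-\gamma'\cdot\gamma)u$, which gives (3).
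\end{proof}

\begin{lemma}\label{hub}
There are a connected set $\cS\subset\Delta$, invariant under $\pm\pi$, and elements $\delta_i\in\Delta$, $u_i\in G$ for $i=1,\dots,\nu$, such that
\begin{enumerate}
\item $p(\cS)$ generates $H$, and $p(u_i)=0$;
\item $\gamma+u_i\in\Delta$ for all $\gamma\in\cS$;
\item $b(u_i,\delta_i)=1$, and all other values of $b$, in either order, between $u_i$ and an element of $\cS\cup\{u_j\}\cup\{\delta_j\}$ are zero.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Generators.} Let $X\subset L$ be a Milnor domain. Its contraction in a ball gives a null-homotopy in $P$. This lifts to $T^\circ$, because $\varphi$ is $(n+1)$-connected. Any lift defines a homomorphism $\iota:H_n(X)\to G$, which takes vanishing classes to $\Delta$ by Proposition \ref{milnor}.

We claim that, for the domains $X(x,r_1)$ with $x\in\hat L$ and all possible lifts, the images generate $H$. The kernel of $H\to H_{n+1}(P,N^\circ;\Lambda)$ is accounted for by changing the lifts, so we must show that the thimbles generate the latter group. They generate $H_{n+1}(P,N;\Lambda)$, by Propositions \ref{lefschetz} and \ref{amb}. The group $H_{n+1}(N,N^\circ;\Lambda)$ is generated by the cylinders $C_j\times[\theta_-,\theta_+]$, where $\theta_-<0<\theta_+$ are levels of $L$. Since $C_j$ bounds a disc in its leaf of $V$, such a cylinder is homologous to the difference of two elements of $\pi_{n+1}(\hat L,L)$. These are sums of thimbles, by Proposition \ref{lefschetz}.

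\emph{Connectedness.} Suppose that two Milnor domains both contain a third. Then they have adjacent vanishing classes, the first of which is supported in the third domain. To see this, take adjacent vanishing classes $\gamma,\gamma'$ of the third, and use (F). For $n$ even they are vanishing classes in all three domains. For $n$ odd each of the two domains has a vanishing class among $\gamma,\gamma',\gamma+\gamma'$. These two are adjacent or equal, and in the latter case we replace the second by a neighbor.

If $x$ and $x'$ are at distance at most $r_1/2$, then $X(x,r_1)$ and $X(x',r_1)$ both contain $X(x,r_0)$. So we can follow any path of $\hat L$ by a chain of adjacent elements of $\Delta$. Choose finitely many elements generating $H$. Join them by chains, and add chains following loops of $L$ which generate $\pi$. Let $\cS$ be the orbit of all these under $\pm\pi$. It is connected, and it is supported in finitely many Milnor domains.

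\emph{The classes $u_i$.} Choose $x_0$ in a third leaf of $V$, and put $X=X(x_0,r_2)$. It has a product neighborhood in $N$ disjoint from $P$ and from the domains supporting $\cS$, and $L$ meets this neighborhood in a dense set of plaques. By Moser's argument these plaques are symplectic copies of $X$. The homology of $X(x_0,r_1)$ contains two hyperbolic planes. So by (F) it contains a class $u$, and a vanishing class $\delta$ of $X$, with $u\cdot u=0$, $q(u)=0$ and $u\cdot\delta=1$.

Let $X^0$ and $X^1$ be two of the plaques, the lower one being $X^0$. Choose $\iota^0$ for $X^0$, and obtain $\iota^1$ from it by adding the cylinders between the plaques. Let $x^j$ be the point corresponding to $x_0$ at the level of $X^j$. The class $u$ is supported in $B(x^j,2Ar_1)$. Take a path in $\hat L$ from $x^j$ to the center of a domain supporting $\cS$, and let $y$ be its last point at distance $4Ar_1$ from $x^j$. Both $X^j$ and $X(y,r_1)$ contain $X(y,r_0)$. This gives a vanishing class $\gamma$ of $X^j$, supported in $X(y,r_0)$, and a chain from $\iota^j(\gamma)$ to $\cS$ orthogonal to $\iota^j(u)$. By (F), $\gamma+u$ is also a vanishing class of $X^j$. By Lemma \ref{eichler}(1), $\gamma+\iota^j(u)\in\Delta$ for all $\gamma\in\cS$.

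The set $\cS\cup\{\gamma+\iota^1(u)\}$ is connected and orthogonal to $u_1=\iota^0(u)-\iota^1(u)$. Applying Lemma \ref{eichler}(1) again, we get $\gamma+u_1\in\Delta$. The class $u_1$ is represented by the cylinder over $u$, which lies in $N^\circ$. So $p(u_1)=0$, and the values of $b$ on $u_1$ are intersection numbers with this cylinder. The sphere $\delta$ in $X^0$ meets the cylinder algebraically once when pushed up, and misses it when pushed down. Thus $\delta_1=\pm\iota^0(\delta)$ satisfies (3). Repeat the construction in $\nu$ disjoint intervals of levels.
\end{proof}

\begin{proof}[Proof of Proposition \ref{handles}]
We construct $x_j$ by induction, in the form
$$x_j=\delta_j+y+\sum_{i<j}a_iu_i+au_j,\qquad y\in\mathrm{span}\,\cS,\quad a_i,a\in\Lambda.$$
Choose $y$ with $p(\delta_j+y)=e_j$, and put $a_i=-b(\delta_j+y,x_i)$. The union of $\cS$ and the orbits of the elements $\gamma+u_i$, for $i<j$, is connected and orthogonal to $u_j$. By Lemma \ref{eichler}(2), $x_j\in\Delta$ for some $a$. By Lemma \ref{hub}, $p(x_j)=e_j$ and $b(x_j,x_i)=0$ for $i<j$, whatever the value of $a$.

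Adding $a'u_j$ to $x_j$ adds $a'$ to $b(x_j,x_j)$. Every element of $\pi$ is a product of two elements of $\cS$. So, by \eqref{self} and Lemma \ref{eichler}(3), we can arrange $b(x_j,x_j)=\sigma_j^n$. For $n$ odd this implies $\fm=0$, and we are done.

For $n$ even it implies that $\fm$ is a sum of elements $g\in\pi$ with $g^2=1$, each of order two in $\Lambda/\{a+\bar a\}$. We remove them by changing the sphere, without changing its class. Write $x=x_j$ and $u=u_j$.

\emph{The case $g\ne1$.} Choose capped spheres representing $\gamma\in\cS$, $\gamma+u$, $x$, and a chain in $\cS$ from $\gamma$ to $g\gamma$. Put the spheres and the caps in general position. A regular neighborhood of the union of the caps has free fundamental group, and each double point has a label in $\pi$. Lift these labels tautologically to the free group $\mathbb F$ on $\pi\setminus\{1\}$, ordering the spheres as listed. All the constructions above can be carried out in this neighborhood with coefficients in $\Z[\mathbb F]$. The relations $u\cdot u=0$ and $u\cdot x=1$ persist, and so does the orthogonality of $u$ to the chain. The chain now joins $\gamma$ to $t\gamma$, for some lift $t$ of $g$.

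Lemma \ref{eichler}(3) gives a capped vanishing sphere in the class $x'=x+a'u$, with $a'=t-t^{-1}$. Write $w=b(x,u)$, so that $b(u,x)=1-\bar w$. Since $\mathbb F$ has no torsion, $b(u,u)=v-\bar v$ for some $v$. Then
$$b(x',x')-b(x,x)=c-\bar c,\qquad c=t+w\bar a'+a'v\bar a' .$$
By \eqref{self}, and again because $\mathbb F$ has no torsion, the self-intersection changes by $c$ plus an integer. On passing to $\Lambda$ the element $a'$ becomes zero. So the class is still $x$, and $\fm$ has changed by $g$ plus an integer.

\emph{The case $g=1$.} Let $\delta$ be a Lagrangian sphere meeting our sphere $S$ once. We may take for it the image of the partner of the small sphere from which $S$ was obtained. Their plumbing $\Omega$ is the fibre of a Lefschetz fibration of the ball with two critical points. We can make $S$ the vanishing cycle of an embedded path, while $S'=\tau_\delta^{\pm2}(S)$ is the vanishing cycle of a path which crosses itself once, in a loop around the critical value of $\delta$. The two spheres lying over the crossing differ by $\tau_\delta$ and have odd intersection. So the Lagrangian thimble of $S$ is embedded, and that of $S'$ has an odd number of double points.

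The spheres $S$ and $S'$ are homotopic in $\Omega$, and the ball is contractible. By the Smale--Hirsch theorem the second thimble is regularly homotopic, as the core of a $\sigma$-handle, to the union of the first with an immersed cylinder in a collar of $\Omega$. This cylinder has an odd number of double points. Adding it to our handle in $T$ gives a handle on $S'$ in the same class, and changes $\fm$ by $1$. For $\sigma=-1$ we reverse the orientation of the base.
\end{proof}

\section{The open and non-exact cases.}\label{open}

The first two parts of Corollary \ref{cor} are special cases of Theorem \ref{main}. For the third, exhaust the manifold by compact connected domains $W_1\subset W_2\subset\cdots$ whose complements have no relatively compact components. Each component of $W_{j+1}\setminus\mathrm{int}\,W_j$ has non-empty positive end. So Theorem \ref{main} extends the Liouville form from $W_j$ to $W_{j+1}$, and the homotopy of $J$ is fixed on $W_j$. Inserting a piece of symplectization of length one along each $\partial W_j$ makes the Liouville field complete.

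Finally, as in \cite{EM}, the cohomology class can be prescribed. Let $\lambda$ be given by Theorem \ref{main}, and let $\varpi$ be a closed $2$-form supported in the interior of $W$. For large $C$ the form $C\,d\lambda+\varpi$ is symplectic, with the same contact boundary. Thus every class in $H^2(W,\partial W;\R)$ is represented by a symplectic cobordism structure in the given homotopy class.

\end{document}
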